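\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\swapnumbers
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{mtheo}[equation]{Main Theorem}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\G{\mathcal G}
\def\N{\mathcal N}
\def\s{\mathfrak s}
\def\e{\varepsilon}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title[Gehring's Exponent for Small Dilatation]
{Gehring's Exponent and Astala's Distortion Theorem in Space for Maps of Small Earle--Ahlfors Dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$, and let $f$ be a quasiregular map in $\R^n$ with Earle--Ahlfors dilatation at most $K$, where $1<K\le K_0(n)$. We prove that $Df$ is locally in weak $L^{nK/(K-1)}$. This is exactly the exponent predicted by Gehring's conjecture. If $f$ is a homeomorphism, it follows that
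\[
\frac1K\Bigl(\frac1{\dim E}-\frac1n\Bigr)\le \frac1{\dim fE}-\frac1n\le K\Bigl(\frac1{\dim E}-\frac1n\Bigr),
\]
and both bounds are optimal. The integrability theorem persists along an initial segment of the scale that joins the Earle--Ahlfors dilatation to the inner dilatation.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $n\times n$ matrix with $\det A>0$ and singular values $\lambda_1\ge\dots\ge\lambda_n$. Its \emph{outer} and \emph{inner} dilatations are $K_O=\lambda_1^n/\det A$ and $K_I=\det A/\lambda_n^n$. Its \emph{Earle--Ahlfors dilatation} $K_E$, see \cite{Ah}, is given by
\[
(\log K_E)^2=\frac n{n-1}\sum_{i=1}^n\log^2\frac{\lambda_i}{(\det A)^{1/n}}.
\]
Up to normalization, $\log K_E$ is the Riemannian distance by which $A$ moves the standard conformal structure. In particular $K_E(A^{-1})=K_E(A)$. For $0\le\tau\le1$ put $\K_\tau=K_E^{1-\tau}K_I^{\tau/(n-1)}$. Then
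\begin{equation}\label{e.chain}
K_I^{1/(n-1)}=\K_1\le\K_\tau\le \K_0=K_E\le K_O .
\end{equation}
For $f\in W^{1,n}_{\rm loc}(\Omega,\R^n)$ we write $\K_\tau(f)\le K$ if, at almost every point, either $Df=0$, or $\det Df>0$ and $\K_\tau(Df)\le K$. The same convention applies to the other dilatations. Such maps are quasiregular, hence continuous \cite{Re}.

All the quantities in \eqref{e.chain} equal $K$ for the radial stretch $x|x|^{1/K-1}$, whose derivative is locally in weak $L^p$, but not in $L^p$, for
\begin{equation}\label{e.p}
p=\frac{nK}{K-1}.
\end{equation}
The central problem of higher integrability is whether this example is the worst one. In the plane the dilatations coincide, and Astala \cite{As} proved that it is. He deduced the sharp bounds for the distortion of Hausdorff dimension, which Lacey, Sawyer and Uriarte-Tuero \cite{LSU} refined to Hausdorff measure. In space, Gehring \cite{G1,G2} conjectured that a quasiconformal map with $\max(K_O,K_I)\le K^{n-1}$ lies in $W^{1,s}_{\rm loc}$ for all $s<p$.

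Huang, Bian and Li \cite{HBL} recently obtained the exponent \eqref{e.p}, for all $n$ and $K$, under the hypothesis $K_O(f)\le K$. They build on the computation of the norm of the Beurling transform by Agazzi et al.\ \cite{Ag}. Their hypothesis is the most restrictive one in \eqref{e.chain}, and it is not preserved by passing to the inverse map. For small dilatation we reach $K_E$, and go somewhat beyond it.

\begin{mtheo}\label{t.main}
For every $n\ge3$ there are $K_0>1$ and $\tau>0$ with the following property. If $1<K\le K_0$ and $\K_\tau(f)\le K$, in particular if $K_E(f)\le K$, then
\[
Df\in L^{p,\infty}_{\rm loc}(\Omega),\qquad p=\frac{nK}{K-1}.
\]
\end{mtheo}

The symmetry of $K_E$ now gives Astala's theorem in space in its two-sided form.

\begin{corollary}\label{c.dim}
Let $f$ be quasiconformal in $\Omega\subset\R^n$, with $K_E(f)\le K$ and $1<K\le K_0$. Let $E\subset\Omega$ be compact and $0<t<n$.
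\begin{itemize}
\item[(a)] If $\dim E=t$, then
\[
\frac1K\Bigl(\frac1t-\frac1n\Bigr)\le\frac1{\dim fE}-\frac1n\le K\Bigl(\frac1t-\frac1n\Bigr).
\]
Neither bound can be improved, for any $t$.
\item[(b)] If $E$ has zero $t$-dimensional packing measure, then $\H^{t'}(fE)=0$, where $t'=\frac{nKt}{n+(K-1)t}$.
\end{itemize}
\end{corollary}

Here is one measure of the gain. If $\max(K_O,K_I)\le Q$, then $K_E\le Q^{1/\sqrt{n-1}}$. So for $Q$ near $1$ we obtain the exponent $n/(1-Q^{-a})$ with $a=1/\sqrt{n-1}$. The bound for $K_O$ gives $a=1$, and the conjectured value is $a=1/(n-1)$. In dimension $n=2l$, applications of the Beltrami equation for forms \cite{IM} are announced in \cite{Ag}. That equation is governed by the ratio $\lambda_1\cdots\lambda_l/(\lambda_{l+1}\cdots\lambda_n)$, which also dominates $K_E$.

We do not prove Gehring's conjecture in full. It would follow from the statement of the Main Theorem with $\tau=1$ and $K_0=\infty$, whereas our argument needs both $\tau$ and $K_0-1$ to be small. Also, the hypothesis in (b) is stronger than the hypothesis $\H^t(E)=0$ of \cite{LSU}.

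We describe the proof. As in \cite{Ag,HBL}, the map is truncated at every level $t$ by an $L^2$ projection, and each truncation gives an integral inequality. We use the inequality that \cite{HBL} use for $n=3$. Our first observation is that for nearly conformal matrices it works in every dimension, and with a quadratic remainder. Taken alone it is not enough: after integration in $t$, its integrand is negative at some matrices with $K_E=K$.

The main new ingredient is a null Lagrangian which is \emph{cubic} in the difference of the truncations at levels $t$ and $Kt$. It distinguishes the derivative of the radial stretch from the other matrices with the same $K_E$. We correct it so that it is exactly stationary at the radial stretch, and its errors are then absorbed by the quadratic remainder. The idea of coupling levels in order to cancel a first variation is taken from \cite{HBL}, where it is applied to quadratic expressions in odd dimensions.

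Section~\ref{s.2} states the principal propositions. The inequality at a single level is proved in Section~\ref{s.3}, and the cubic correction is analyzed in Section~\ref{s.4}. Section~\ref{s.5} completes the proofs. Unless indicated otherwise, $c$, $C$ and the constants implicit in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $n$.

\section{Principal Propositions}\label{s.2}

Write $A:B=\tr(A^TB)$ and $|A|^2=A:A$. The cofactor matrix $\cof A$ is the gradient of $\det$ at $A$. Throughout,
\[
\e=\log K,\qquad q=p-n,\qquad b_0=1-1/K=n/p .
\]
Thus $p\simeq q\simeq1/\e$ and $K^p\simeq1$. The Main Theorem reduces to a statement on the torus $\T^n$.

\begin{lemma}\label{l.torus}
Let $\tau$ and $\e$ be small, depending on $n$. Let $F\in W^{1,n}(\T^n,\R^n)$, and suppose that $A=DF$ satisfies, almost everywhere on $\{|A|\ge1/\e\}$,
\begin{equation}\label{e.hyp}
\det A>0,\qquad \log\K_\tau(A)\le\e+1/|A| .
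\end{equation}
Then $DF\in L^{p,\infty}(\T^n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\eta\ge0$ be a smooth cutoff supported inside a cube in $\Omega$. After rescaling, regard $F=\eta f$ as a map of $\T^n$. Multiplying $f$ by a small constant, we may assume $|f\otimes\nabla\eta|\le c$. Where $|DF|\ge1/\e$, all singular values of $\eta Df$ are comparable to $|DF|$. Adding $f\otimes\nabla\eta$ changes their logarithms by $O(c/|DF|)$. So \eqref{e.hyp} holds if $c$ is small.
\end{proof}

Call a measurable family of matrices $W=(W_t)_{t>0}$ \emph{admissible} for $A$ if, for almost every $t$,
\[
\text{either}\quad |W_t|=\sqrt n\,t,\qquad\text{or}\quad W_t=A\ \text{ and }\ |A|<\sqrt n\,t .
\]
We denote by $S$ the set of levels $t$ of the first kind. The next result is contained in \cite[Lemma 2.2]{HBL}; the scalar case is \cite[Lemma 4]{Ag}. We recall the proof given in \cite{HBL}.

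\begin{proposition}\label{p.proj}
For $F\in W^{1,n}(\T^n,\R^n)$ there are Lipschitz maps $w_t:\T^n\to\R^n$ such that $W_t=Dw_t(x)$ is admissible for $DF(x)$ at almost every $x$, and
\[
\int_{\T^n}Dw_t:(DF-Dw_t)\,dx\ge0,\qquad t>0 .
\]
\end{proposition}

\begin{proof}
Let $w=w_t$ be the $L^2$ projection of $F$ onto the closed convex set $\{v:|Dv|\le\sqrt n\,t\}$, and put $h=F-w$. Then $\int h\cdot(v-w)\le0$ for all $v$ in this set. Testing with $w(\cdot\pm y)$, adding, and letting $y\to0$ along each axis gives $\int Dh:Dw\ge0$.

Let $g=\sqrt n\,t-|Dw|$, and let $\xi=gh/|h|$, with $\xi=0$ where $h=0$. Denote by $w^\rho$ and $g^\rho$ the averages over balls of radius $\rho$, and let $\psi_\rho$ be a standard mollifier. Then $|Dw^\rho|\le\sqrt n\,t-g^\rho$ and $\rho|D(\psi_\rho*\xi)|\lesssim g^\rho$. So $v=w^\rho+c\rho\,\psi_\rho*\xi$ is a competitor, and
\[
c\rho\int h\cdot(\psi_\rho*\xi)\le\int h\cdot(w-w^\rho)\lesssim\rho^2\|Dh\|_2\|Dw\|_2 .
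\]
Letting $\rho\to0$ gives $g|h|=0$. Hence $Dh=0$ almost everywhere on $\{g>0\}$. Finally, $t\mapsto w_t$ is continuous in $L^2$, so $Dw_t(x)$ has a jointly measurable representative.
\end{proof}

Define
\begin{align*}
\Phi_t(A,W)&=\det A-\det W-\tfrac12(A-W):(t^{n-2}W+\cof W),\\
\varphi_t(A)&=\det A-t^{n-1}\tr A+(n-1)t^n .
\end{align*}
Then $\Phi_t(A,A)=0$ and $\Phi_t(A,tI)=\varphi_t(A)$. The Jacobian of every linear combination of periodic maps has integral zero. Together with Proposition~\ref{p.proj}, this gives
\begin{equation}\label{e.intPhi}
\int_{\T^n}\Phi_t(DF,Dw_t)\,dx\le0 .
\end{equation}

\begin{proposition}\label{p.single}
There are $c,\eta>0$ such that the following holds. Let $A$ be a positive diagonal matrix with $\lambda_1/\lambda_n$ sufficiently close to $1$, and let $|W|=\sqrt n\,t$.
\begin{itemize}
\item[(a)] If $\tr A\ge(1-\eta)nt$, then $\Phi_t(A,W)\ge\varphi_t(A)+c\,t^{n-2}|W-tI|^2$.
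\item[(b)] If $\tr A\le(1-\eta)nt$, then $\Phi_t(A,W)\ge c\,t^n$.
\end{itemize}
\end{proposition}

We turn to the cubic correction. Let $M(W,W')$ be the coefficient of $z^3$ in $\det(W+z(W'-W))$, and let
\[
R(W,W')=\det W'-\det W-(W'-W):\cof W .
\]
Define a polynomial $\kappa$, a signed measure $k$ on $[1,K]$, and a constant $c_0$ by
\begin{gather*}
\kappa(r)=(n-2)(r-1)-\tbinom{n-2}2(r-1)^2,\\
\int g\,dk=\kappa(K)g(K)-\int_1^Kg(r)\kappa'(r)\,dr,\\
c_0=\tbinom{n-1}2K^{1-p}(K-1)^2-\int r^{-q}(1-r^{1-n})\,dk(r).
\end{gather*}
The measure $k$ has total variation $O(\e)$, and $c_0=O(\e^2)$. Put
\[
N_t[W]=M(W_t,W_{Kt})-\int R(W_t,W_{rt})\,dk(r)+c_0(\det A-\det W_t).
\]
When $A=DF$ and $W_t=Dw_t$, each of the three terms has integral zero over $\T^n$.

The cubic term must be cut off where it is large. We use Lipschitz truncation \cite{AF}, in the form of \cite[Proposition A.1]{FJM}, whose proof applies on the torus. Given a Lipschitz map $u$ and $\lambda>0$, it provides $\tilde u$ with
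\[
|D\tilde u|\lesssim\lambda,\qquad|\{\tilde u\ne u\}|\lesssim\lambda^{-2}\int_{|Du|>\lambda}|Du|^2 .
\]
Take $u=w_{Kt}-w_t$ and $\lambda=20\sqrt n\,\e t$. The function $M(Dw_t,Dw_t+D\tilde u)$ has integral zero and is $O(\lambda^3t^{n-3})$. It agrees with $M(Dw_t,Dw_{Kt})$ almost everywhere on $\{\tilde u=u\}$. Hence, with $C_*=C_*(n)$,
\[
\int_{|Du|\le\lambda}M(Dw_t,Dw_{Kt})\,dx\le C_*\e\,t^{n-2}\int_{|Du|>\lambda}|Du|^2\,dx .
\]
Accordingly, let $N_t^*[W]$ be obtained from $N_t[W]$ by replacing $M(W_t,W_{Kt})$ with $-C_*\e t^{n-2}|W_{Kt}-W_t|^2$ whenever $|W_{Kt}-W_t|>20\sqrt n\,\e t$. For $\delta,\Lambda>0$ set
\[
\G_\Lambda(A,W)=\int_0^{K\Lambda}\Phi_t(A,W_t)\,t^{q-1}dt+\frac\delta\e\int_0^\Lambda N_t^*[W]\,t^{q-1}dt .
\]
By \eqref{e.intPhi} and Fubini's theorem,
\begin{equation}\label{e.intG}
\int_{\T^n}\G_\Lambda\bigl(DF,(Dw_t)_{t>0}\bigr)\,dx\le0 .
\end{equation}
The heart of the paper is a pointwise lower bound for this integrand.

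\begin{proposition}\label{p.point}
There are constants $c,C,m>0$, depending only on $n$, with the following property. Let $\delta$ be small, and let $\e$ and $\tau$ be small in terms of $\delta$. Let $W$ be admissible for $A$, and let $\Lambda>0$.
\begin{itemize}
\item[(a)] If $|A|\ge1/\e$ and \eqref{e.hyp} holds, then
\begin{align*}
\G_\Lambda(A,W)\ge{}&c\,\e^3\Lambda^p\chi_{\{T\ge K^m\Lambda\}}-C\delta\e^3\Lambda^p\chi_{\{T\ge\Lambda/K\}}\\
&-CT^{p-1}\chi_{\{T<K^m\Lambda\}},
\end{align*}
where $T=T(A)\simeq|A|$ is a continuous function of $A$.
\item[(b)] If $|A|<1/\e$, then $\G_\Lambda(A,W)\ge-C(n,K)$.
\end{itemize}
\end{proposition}

\section{The Proof of Proposition~\ref{p.single}}\label{s.3}

By homogeneity, take $t=1$. Let $s_1,\dots,s_n$ be the singular values of $W$, so that $\sum s_i^2=n$. Put
\[
P=\prod_is_i\le1,\qquad\sigma=\sum_is_i,\qquad\sigma'=\sum_i\prod_{j\ne i}s_j .
\]

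\begin{lemma}\label{l.elem}
We have $\sigma'\le2+(n-2)P$ and $n-\sigma\ge\frac49(1-P)$. If $P>0$, then also $\sum_i\min(s_i,P/s_i)\ge(n-1)P$.
\end{lemma}

\begin{proof}
By continuity assume $P>0$. Let $d(s)=\frac12(s^2-1)-\log s\ge0$ and $d_i=d(s_i)$. Then $D:=\sum d_i=-\log P$. Since $d''=1+s^{-2}$, we have $d(s)\ge(1-s)^2$ for $s\le1$, and the reverse inequality for $s\ge1$.

For the first assertion, let
\[
\beta(s)=\frac1s-1+\frac{s^2-1}2=\frac{(1-s)^2(s+2)}{2s}\ge0 .
\]
Then $1+\beta/2\le e^d$. Indeed, $d-\log(1+\beta/2)$ vanishes at $s=1$, and its derivative $(s-1)(s^3+s^2-s+1)/(s^3+s+2)$ has the sign of $s-1$. Therefore
\[
\frac{\sigma'}P-(n-2)=2+\sum\beta(s_i)\le2\prod\bigl(1+\tfrac12\beta(s_i)\bigr)\le\frac2P .
\]

For the second, let $s\le1$ and use $e^u\ge1+u+u^2/2$ with $u=(1-s^2)/2$. This gives
\[
1-e^{-d(s)}\le(1-s)^2\bigl(1+\tfrac18s(1-s)(3+s)\bigr)\le\tfrac98(1-s)^2 .
\]
For $s\ge1$ we have $1-e^{-d}\le d\le(1-s)^2$. So
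\[
1-P\le\sum(1-e^{-d_i})\le\tfrac98\sum(1-s_i)^2=\tfrac94(n-\sigma).
\]

For the third, we may assume $D>0$. Put $\ell_i=-\log s_i$, so that $\sum\ell_i=D$. By $e^y\ge1+y$,
\[
\sum\min(s_i/P,1/s_i)\ge n+D-\sum(2\ell_i-D)_+ .
\]
Only indices with $s_i<1$ contribute to the last sum. For these, with $x=d_i/D\le1$,
\[
D-d_i+x\ge(1-s_i)^2(1/x-1)+x\ge1-s_i^2=2\ell_i-2d_i .
\]
Thus $2\ell_i-D\le d_i+d_i/D$, and the last sum is at most $D+1$.
\end{proof}

Put $V=\frac12(W+\cof W)$ and $\Theta=\frac12\bigl(n+2+(n-2)\det W\bigr)-\tr V$. Since $|W|^2=n$ and $W:\cof W=n\det W$,
\begin{equation}\label{e.Theta}
\Phi_1(A,W)=\varphi_1(A)+\Theta+(A-I):(I-V).
\end{equation}
If $\det W\ge0$, the bound $\tr\cof W\le\sigma'$ and Lemma~\ref{l.elem} give
\[
2\Theta\ge n-\tr W=\tfrac12|W-I|^2\ge n-\sigma .
\]
If $\det W<0$, the singular values of $2V$ are $|s_i-P/s_i|$. Hence $2\tr V\le\sigma+\sigma'-2(n-1)P\le\sigma+2-nP$, that is, $2\Theta\ge n-\sigma+2P$. In both cases
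\begin{equation}\label{e.Theta2}
\Theta\ge\tfrac29(1-|\det W|)+\max(0,-\det W),\qquad\Theta\gtrsim|W-I|^2 .
\end{equation}

To prove (a), write $W=I+Z$ and $\lambda=\tr A/n$. Since $\tr Z=-|Z|^2/2$, we have $V-I=\frac12(Z-Z^T)+O(|Z|^2)$. So the diagonal entries of $I-V$ are $O(|Z|^2)$. Also $\tr(I-V)\ge|Z|^2/4$, because $\sigma'\le n$. Thus \eqref{e.Theta} gives
\[
\Phi_1-\varphi_1\ge\bigl(c+\tfrac14(\lambda-1)_+-C\eta-C|A-\lambda I|\bigr)|Z|^2 .
\]
This proves (a) when $\eta$ and $|A-\lambda I|/\lambda$ are small.

For (b), by compactness it suffices to show that $\Phi_1(\lambda I,W)>0$ for $0\le\lambda<1$. By \eqref{e.Theta},
\[
\Phi_1(\lambda I,W)=\lambda^n-n\lambda+n-1+\lambda\Theta-\tfrac{n-2}2(1-\lambda)(1-\det W).
\]
Insert the first bound of \eqref{e.Theta2}. The result is affine in $\det W$ on $[-1,0]$ and on $[0,1]$. Its values at $-1$, $0$ and $1$ are
\[
\lambda^n+1-\lambda,\qquad\lambda^n+\tfrac n2(1-\lambda)-\tfrac79\lambda,\qquad\lambda^n-n\lambda+n-1 .
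\]
The first and third are positive. So is the second, because
\[
\min_{0\le\lambda\le1}\bigl(\lambda^n+\tfrac n2(1-\lambda)\bigr)=\tfrac12+\tfrac{n-1}2\bigl(1-2^{-1/(n-1)}\bigr)\ge\tfrac32-2^{-1/2}>\tfrac79 .
\]
This completes the proof of Proposition~\ref{p.single}.

\section{The Proof of Proposition~\ref{p.point}}\label{s.4}

We dispose of (b) first. If $|W|=\sqrt n\,t$, then $\Phi_t(0,W)\ge t^n$. Hence $\Phi_t(A,W_t)\ge\frac12t^n\chi_S(t)$ for $t\ge t_0=C/\e$. Since $W_t=A$ off $S$,
\[
|N_t^*[W]|\lesssim\e t^n\bigl(\chi_S(t)+\chi_S(Kt)\bigr)+t^n\int\chi_S(rt)\,d|k|(r).
\]
So for small $\delta$ the levels above $t_0$ make a nonnegative contribution to $\G_\Lambda$. The levels below $t_0$ contribute at least $-C(n,K)$.

The rest of the section proves (a). The quantity $\G_\Lambda$ is unchanged if all matrices are multiplied on the left and on the right by fixed rotations. So assume that $A$ is diagonal, with positive decreasing entries.

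The function $t\mapsto\varphi_t(A)$ is positive at $0$. It decreases to a nonpositive minimum at $t=\tr A/n$, and then increases. Let $T$ be its largest zero. Under simultaneous scaling of $A$, $W$, $t$ and $\Lambda$, the quantity $\G_\Lambda$ is homogeneous of degree $p$. We therefore normalize $T=1$. Hypothesis \eqref{e.hyp} becomes
\[
\log\K_\tau(A)\le\e+\varrho,
\]
where $\varrho\le\e$ is the value of $1/|A|$ before normalization.

\subsection*{The shape of $A$}
Write $A=I+Y$ with $Y=\operatorname{diag}(y_1,\dots,y_n)$, and let $e_j$ be the elementary symmetric functions of the $y_i$. Put $b=-\tr Y\ge0$. The equation $\varphi_1(A)=0$ says that
\begin{equation}\label{e.root}
e_2+\dots+e_n=0,\qquad\det A=1-b .
\end{equation}
For $\tau\le\frac12$ we have $\log K_E(A)\le4\e$, so $Y\to0$ as $\e\to0$. By \eqref{e.root}, $b^2-|Y|^2=2e_2=O(|Y|^3)$. It follows that both $|Y|$ and $\log K_E(A)$ equal $(1+o(1))b$. In particular $b,|Y|\le6\e$, and $T\simeq|A|$ before normalization. Set
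\begin{gather*}
\Pi=\operatorname{diag}(0,\dots,0,1),\qquad A_0=I-b_0\Pi,\\
\Delta^2=\sum_{i<n}y_i^2,\qquad\omega=\Delta+|b-b_0| .
\end{gather*}
Thus $A_0$ is the derivative of the radial stretch, and $|A-A_0|\lesssim\omega\lesssim\e$.

\begin{lemma}\label{l.shape}
If $b\ge\e/2$, then
\[
|e_2|\lesssim\e\Delta^2,\qquad e_3\gtrsim\e\Delta^2,\qquad b-b_0\le\varrho+C(\e+\tau)\Delta^2/\e .
\]
\end{lemma}

\begin{proof}
Let $\mu=\sum_{i<n}y_i$. By \eqref{e.root}, $y_n\mu=O(\Delta^2)$. As $y_n\le-b/n$, we get $|\mu|\lesssim\Delta^2/\e$. Hence $e_j=O(\e^{j-2}\Delta^2)$ for $j\ge3$, and the bound for $e_2$ follows from \eqref{e.root}.

Consequently $b=|Y|+O(\Delta^2)$, and Newton's identity gives
\[
3e_3=\sum y_i^2(y_i+b)-be_2=\sum y_i^2(y_i+|Y|)+O(\e^2\Delta^2).
\]
Here $y_n\ge-|Y|$, and $y_i\ge-|Y|/\sqrt2$ for $i<n$. This proves the bound for $e_3$.

Finally let $x_i=\log(1+y_i)$ and $\ell=-\sum x_i=-\log(1-b)$. Then $\sum_{i<n}x_i=\mu+O(\Delta^2)$, and $\sum_{i<j}x_ix_j=e_2+O(\e\Delta^2)$. So
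\begin{align*}
(\log K_E)^2&=\ell^2-\tfrac{2n}{n-1}\sum_{i<j}x_ix_j=\ell^2+O(\e\Delta^2),\\
\tfrac1{n-1}\log K_I&=\ell+\tfrac n{n-1}\sum_{i<n}x_i=\ell+O(\Delta^2/\e).
\end{align*}
Thus $\ell\le\e+\varrho+C(\e+\tau)\Delta^2/\e$. It remains to note that $b-b_0\le(\ell-\e)_+$.
\end{proof}

\subsection*{The remainder}
The model family is $W^0_t=tI$ for $t<1$, and $W^0_t=A$ for $t>1$. We measure how far $W$ is from it. Let $S^*$ be the symmetric difference of $S$ and $(0,1)$, and put
\begin{gather*}
\s(t)=t^{n-2}|W_t-tI|^2\chi_S(t)+|\varphi_t(A)|\chi_{S^*}(t),\\
\Sigma=\int_0^{K\Lambda}\s(t)\,t^{q-1}dt .
\end{gather*}
Levels outside $S$ satisfy $t>|A|/\sqrt n\ge1-b/n$. Also
\begin{equation}\label{e.phi}
\varphi_t(A)=(n-1)\int_1^ts^{n-2}\bigl(n(s-1)+b\bigr)\,ds .
\end{equation}
So on $S^*$ the function $\varphi_t(A)$ has the sign of $t-1$, and
\begin{equation}\label{e.slack}
\s(t)\gtrsim t^{n-2}|t-1|\,(b+|t-1|),\qquad t\in S^* .
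\end{equation}
Proposition~\ref{p.single} on $S$, and $\Phi_t=0$ off $S$, now give $\Phi_t\ge\varphi_t\chi_{(0,1)}(t)+c\,\s(t)$. Therefore
\begin{equation}\label{e.base}
\int_0^{K\Lambda}\Phi_t\,t^{q-1}dt\ge\int_0^{\min(1,K\Lambda)}\varphi_t\,t^{q-1}dt+c\,\Sigma .
\end{equation}
By \eqref{e.root},
\begin{equation}\label{e.G0}
G_0:=\int_0^1\varphi_t\,t^{q-1}dt=\frac{n-1}{q(p-1)}\,(b_0-b).
\end{equation}
The coefficient of $b_0-b$ is comparable to $\e^2$. Lemma~\ref{l.shape} allows $b$ to exceed $b_0$, and it is this loss that the cubic term will repair.

\subsection*{The correction at the model family}
Write $\N[W]=\int_0^\infty N_t[W]\,t^{q-1}dt$.

\begin{lemma}\label{l.model}
If $b\ge\e/2$, then $\N[W^0]\ge c\,\e^2\Delta^2-C\e^3|b-b_0|$.
\end{lemma}

\begin{proof}
First let $A=I-b\Pi$. Let $B$ denote either $M$ or $R$, and put $\pi(x,y)=B(xI,yI)$. This polynomial is homogeneous of degree $n$. Since $B(tI,\cdot)$ is affine in each diagonal entry and symmetric in these entries, $B(tI,A)=\pi(t,1)-\frac bn\pi_y(t,1)$. For $b=b_0=n/p$, Euler's identity gives
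\[
B(tI,A_0)\,t^{q-1}=\frac1p\,\frac d{dt}\bigl(t^q\pi(t,1)\bigr).
\]
Hence, when $A=A_0$ and $1<r\le K$,
\[
\int_0^\infty B(W^0_t,W^0_{rt})\,t^{q-1}dt=\frac{r^{-p}\pi(1,r)}p-\frac{r^{-q}\pi(1/r,1)}p=0 .
\]
Also $\int_0^1(1-b_0-t^n)t^{q-1}dt=0$. So $\N[W^0]$, which is affine in $b$, vanishes at $b_0$. Its slope is $O(\e^3)$. Indeed $c_0/q=O(\e^3)$, and on $[1/K,1]$ the derivative $\pi_y(t,1)$ is $O(\e^2)$ for $M$ and $O(\e)$ for $R$.

A general $A$ has the same trace and determinant as $I-b\Pi$, by \eqref{e.root}. So only the term $M(tI,A)$ changes, and $\N[W^0]$ increases by
\[
\int_{1/K}^1\bigl(e_3+(n-2)(1-t)e_2\bigr)\,t^{p-4}dt .
\]
By Lemma~\ref{l.shape}, this is at least $c\,\e^2\Delta^2$.
\end{proof}

\subsection*{Stability of the correction}
The next lemma is where the particular choices of $k$ and $c_0$ are used.

\begin{lemma}\label{l.stab}
Let $\N^*=\int_0^\Lambda N_t^*[W]\,t^{q-1}dt$. Then
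\begin{equation}\label{e.crude}
|\N^*|\lesssim\e\Sigma+\e^2\int_0^{\min(\Lambda,K)}(\e+|1-t|)\,t^{q-1}dt\lesssim\e\Sigma+\e^4 .
\end{equation}
If $\Lambda\ge K$ and $b\ge\e/2$, then
\begin{equation}\label{e.fine}
|\N^*-\N[W^0]|\lesssim\e\Sigma+\e\,\omega\sqrt{\e\Sigma}.
\end{equation}
\end{lemma}

\begin{proof}
We pass through an intermediate family. Let $S_0=S^*\cap\{|t-1|\le\e/4\}$. Obtain $W^1$ from $W^0$ by exchanging the values $tI$ and $A$ at the levels $t\in S_0$. Then
\[
|W^1_t|\lesssim t,\qquad|W^1_s-W^1_t|\le10\sqrt n\,\e t\quad\text{for }t\le s\le Kt .
\]
Put $X_t=W_t-W^1_t$. On $S^*\setminus S_0$ we have $|tI-A|\lesssim|t-1|$. So \eqref{e.slack} gives
\begin{equation}\label{e.X}
t^{n-2}|X_t|^2\lesssim\s(t)\ \text{ for a.e.\ }t,\qquad\e^2t^n\lesssim\s(t)\ \text{ on }S^*\setminus S_0 .
\end{equation}
At a pair of matrices of size $O(t)$ and mutual distance $O(\e t)$, the derivatives of order $j\le2$ satisfy
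\begin{equation}\label{e.der}
|\partial^jM|\lesssim\e^{3-j}t^{n-j},\qquad|\partial^jR|\lesssim\e^{2-j}t^{n-j}.
\end{equation}
The bound for $\partial^2R$ requires only the size condition.

\emph{Step 1: expansion around $W^1$.}
We claim that
\begin{equation}\label{e.taylor}
\N^*=\int_0^\Lambda N_t[W^1]\,t^{q-1}dt+\int_0^{K\Lambda}\Gamma(t):X_t\;t^{q-1}dt+O(\e\Sigma),
\end{equation}
where
\begin{equation}\label{e.Gamma}
\begin{split}
\Gamma(t)={}&\partial_1M(W^1_t,W^1_{Kt})-\int\partial_1R(W^1_t,W^1_{rt})\,dk(r)-c_0\cof W^1_t\\
&+K^{-q}\partial_2M(W^1_{t/K},W^1_t)-\int r^{-q}\partial_2R(W^1_{t/r},W^1_t)\,dk(r).
\end{split}
\end{equation}
Here $\partial_1$ and $\partial_2$ are the gradients in the two arguments. A term is omitted when the level of its first argument exceeds $\Lambda$.

Where the cubic term has not been cut off, the claim is Taylor's formula together with \eqref{e.X} and \eqref{e.der}. Where it has, $|X_t|+|X_{Kt}|\ge10\sqrt n\,\e t$. In that case both the replacement for $M$ and the first order Taylor polynomial of $M$ are $O\bigl(\e t^{n-2}(|X_t|+|X_{Kt}|)^2\bigr)$. This proves \eqref{e.taylor}.

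By \eqref{e.der}, $|\Gamma(t)|\lesssim\e^2t^{n-1}$. So $|\Gamma:X_t|\lesssim\e\,\s(t)$ on $S^*\setminus S_0$, and $|\Gamma:X_t|\lesssim\e\,\s(t)+\e^3t^n$ everywhere. For $t>1+\e/4$ we have $N_t[W^1]=0$, and $X_t=0$ unless $t\in S^*\setminus S_0$. For smaller $t$ we have $|N_t[W^1]|\lesssim\e^2(\e+|1-t|)$. This proves \eqref{e.crude}.

From now on $\Lambda\ge K$ and $b\ge\e/2$. The first integral in \eqref{e.taylor} is then $\N[W^1]$. By \eqref{e.slack},
\begin{equation}\label{e.S0}
\e|S_0|^2\lesssim\e\int_{S_0}|t-1|\,dt\lesssim\Sigma,\qquad|t-1|\lesssim\sqrt{\s(t)}\ \text{ on }S_0 .
\end{equation}

\emph{Step 2: the linear term.}
It remains to treat the levels $t\notin S^*\setminus S_0$ with $X_t\ne0$. At these levels $t\le1+\e/4$, $W^1_t=tI$ and $|W_t|=\sqrt n\,t$. Hence $\tr X_t=-|X_t|^2/(2t)$, and the scalar part of $\Gamma$ contributes $O(\e^2\Sigma)$.

The traceless part $\Gamma^\circ(t)$ vanishes for $t<K^{-2}$, since all matrices in \eqref{e.Gamma} are then scalar. For the other levels under consideration we claim that
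\begin{equation}\label{e.traceless}
|\Gamma^\circ(t)|\lesssim\e\bigl(\omega+|S_0|+\sqrt{\s(t)}+\sqrt{\s(Kt)}\bigr).
\end{equation}

The terms in the second line of \eqref{e.Gamma} are scalar unless $W^1_{t/r}=A$. This cannot happen for $r=K$, and it requires $t/r\in S_0$ or $1<t/r<t$. So that line contributes $O\bigl(\e(|S_0|+(t-1)_+)\bigr)$.

In the first line, replace $A$ by $A_0$, at a cost of $O(\e\omega)$. Modulo scalar matrices,
\[
\cof\bigl((1-z)tI+zA_0\bigr)\equiv zb_0\bigl(t+z(1-t)\bigr)^{n-2}\Pi .
\]
Multiply by $1-z$ and read off the coefficients of $z^3$ and $z$. We find
\[
\partial_1M(tI,A_0)\equiv-b_0t^{n-2}\kappa(1/t)\,\Pi,\qquad\partial_1R(tI,A_0)\equiv-b_0t^{n-2}\,\Pi .
\]
Let $\psi$ be the indicator of the levels at which $W^1$ is assigned the value $A$. The first line of \eqref{e.Gamma} is then congruent to $b_0t^{n-2}\Pi$ times
\[
\psi(Kt)\bigl(\kappa(K)-\kappa(1/t)\bigr)-\int_1^K\psi(rt)\kappa'(r)\,dr .
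\]
If $\psi$ were $\chi_{(1,\infty)}$, this would vanish for $t\le1$ and be $O(t-1)$ for $t>1$. Altering $\psi$ on $S_0$ changes it by $O\bigl(|S_0|+|Kt-1|\chi_{S_0}(Kt)\bigr)$. The levels $t>1$ under consideration lie in $S_0$, so \eqref{e.traceless} follows from \eqref{e.S0}.

The interval $[K^{-2},1+\e/4]$ has length $O(\e)$, and $t^q\simeq1$ on it. By Cauchy--Schwarz, \eqref{e.X} and \eqref{e.S0}, the linear term in \eqref{e.taylor} is therefore at most a constant times
\[
\e\Sigma+\e(\omega+|S_0|)\sqrt{\e\Sigma}\lesssim\e\Sigma+\e\,\omega\sqrt{\e\Sigma}.
\]

\emph{Step 3: from $W^1$ to $W^0$.}
Only terms involving a level in $S_0$ contribute to $\N[W^1]-\N[W^0]$. By \eqref{e.der}, replacing $A$ by $A_0$ changes this difference by $O(\e^2\omega|S_0|)=O(\e\omega\sqrt{\e\Sigma})$. So assume $A=A_0$.

Let $\zeta(t)=\operatorname{sign}(t-1)\chi_{S_0}(t)$ and $\widetilde W_t=W^0_t+\zeta(t)b_0\Pi$. Then $W^1_t-\widetilde W_t=|t-1|\chi_{S_0}(t)I$. Hence
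\[
|\N[W^1]-\N[\widetilde W]|\lesssim\e^2\int_{S_0}|t-1|\,dt\lesssim\e\Sigma .
\]
The families $\widetilde W$ and $W^0$ differ only in their last diagonal entries, and $\N$ is jointly affine in those entries. Thus
\[
\N[\widetilde W]-\N[W^0]=b_0\int\zeta(t)\gamma(t)\,t^{q-1}dt,
\]
where $\gamma$ depends only on the other diagonal entries. So $\gamma(t)I$ is the expression \eqref{e.Gamma} evaluated on the scalar family $\min(t,1)I$. At $t=1$ the terms with $\partial_1$ vanish, and
\[
\gamma(1)=-c_0+\tbinom{n-1}2K^{1-p}(K-1)^2-\int r^{-q}(1-r^{1-n})\,dk(r)=0 .
\]
By \eqref{e.der}, $|\gamma(t)|\lesssim\e|t-1|$ on $S_0$. So this last difference is also $O(\e\Sigma)$, and \eqref{e.fine} is proved.
\end{proof}

\subsection*{Conclusion}
Choose $m=m(n)\ge3$ so large that $\varphi_t(A)\gtrsim(1-t)^2$ for $t\le K^{1-m}$. This is possible by \eqref{e.phi}, since $b\le6\e$. We take $\delta$ small, and $\e+\tau\le c\delta$. There are three cases.

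\emph{Case 1: $\Lambda\ge K$.} If $b<\e/2$, then $G_0\gtrsim\e^3$. So \eqref{e.base} and \eqref{e.crude} give $\G_\Lambda\ge0$. If $b\ge\e/2$, then \eqref{e.base}, Lemma~\ref{l.model} and \eqref{e.fine} give
\[
\G_\Lambda\ge G_0+c\Sigma+c\delta\e\Delta^2-C\delta\bigl(\e^2|b-b_0|+\Sigma+\omega\sqrt{\e\Sigma}\bigr).
\]
Now $C\delta\omega\sqrt{\e\Sigma}\le\frac c2\Sigma+C\delta^2\e\omega^2$, and $\e\omega^2\lesssim\e\Delta^2+\e^2|b-b_0|$. Using \eqref{e.G0} and then Lemma~\ref{l.shape}, we obtain
\[
\G_\Lambda\ge\tfrac c2\,\delta\e\Delta^2-C\e^2(b-b_0)_+\ge-C\e^2\varrho .
\]

\emph{Case 2: $K^{-m}<\Lambda<K$.} On $(0,1)$ the function $\varphi_t$ can change sign only from positive to negative. So the integral on the right of \eqref{e.base} is at least $\min(0,G_0)$. By Lemma~\ref{l.shape} and \eqref{e.crude},
\[
\G_\Lambda\ge-C\delta\e^3-C\e^2\varrho .
\]
Note that $\Lambda^p\simeq1$ in this case.

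\emph{Case 3: $\Lambda\le K^{-m}$.} Here $1-t\ge\e$ for $t\le\Lambda$. So \eqref{e.base} and the first bound in \eqref{e.crude} give
\[
\G_\Lambda\ge(c-C\delta)\int_0^\Lambda(1-t)^2t^{q-1}dt\gtrsim\e^3\Lambda^q\ge\e^3\Lambda^p .
\]

To undo the normalization, replace $\Lambda$ by $\Lambda/T$ and multiply by $T^p$. Since $\varrho\simeq1/T$, the three cases give part (a) of Proposition~\ref{p.point}.

\section{The Proofs of Lemma~\ref{l.torus} and Corollary~\ref{c.dim}}\label{s.5}

\begin{proof}[Proof of Lemma~\ref{l.torus}]
Let $T(x)=T(DF(x))$ where $|DF|\ge1/\e$, and $T(x)=0$ elsewhere. Fix $s_1<\infty$ and put
\[
U=\sup_{0<s\le s_1}s^p\,|\{T\ge s\}|<\infty .
\]
For $s\le s_1$, integrate Proposition~\ref{p.point} with $\Lambda=K^{-m}s$, and use \eqref{e.intG}. Since $K^{(m+1)p}\lesssim1$, we obtain
\[
U\le C\delta\,U+C(n,K)\Bigl(1+\int_{\{T<s_1\}}T^{p-1}dx\Bigr).
\]
For any $s_0>0$, the last integral is at most $s_0^{p-1}+(p-1)U/s_0$. Fix $\delta$ with $C\delta\le\frac14$, and then take $s_0$ large in terms of $n$ and $K$. Both terms containing $U$ are absorbed on the left. Thus $U\le C(n,K)$, independently of $s_1$.
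\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dim}]
By a theorem of Gehring and V\"ais\"al\"a \cite{GV}, a quasiconformal map in $W^{1,s}_{\rm loc}$, $s>n$, sends sets of dimension $t$ to sets of dimension at most $st/(s-n+t)$. Let $s\uparrow p$, and note that $pt/(p-n+t)=t'$. This is the left inequality in (a). The right one follows on applying it to $f^{-1}$.

For optimality we use the standard Cantor construction, as in \cite{As}. Place $N$ disjoint closed balls of radius $\rho$ in the unit ball, with $N\rho^n\simeq1$. In each, apply the radial stretch that fixes its boundary, down to radius $a^K\rho$, where $0<a<1$. Inside that radius, repeat the construction after rescaling. The limit map has $K_E\le K$. It takes a self-similar set of dimension $t$ to one of dimension $t_1$, where
\[
N(a^K\rho)^t=1=N(a\rho)^{t_1}.
\]
With $\nu=\log(1/\rho)/\log N$, this says that $1/t-\nu=K(1/t_1-\nu)$. Now let $N\to\infty$, choosing $a$ so that $t$, or $t_1$, stays fixed. Since $\nu\to1/n$, these maps and their inverses show that neither bound can be improved.

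For (b), after multiplying by a cutoff we may assume $Df\in L^{p,\infty}(\R^n)$. Constants may now depend on $f$, $K$ and $t$. Fix $n<s<p$. For a ball $B$ of radius $r_B$ let $a(B)=\bigl(|B|^{-1}\int_B|Df|^s\bigr)^{1/s}$. Morrey's inequality gives $\diam fB\lesssim r_B\,a(B)$. By the weak type bound, any disjoint balls with $a(B)\ge\Lambda$ satisfy $\sum r_B^n\lesssim\Lambda^{-p}$.

Let $E'\subset E$ have $t$-dimensional packing premeasure less than $\mu$. For large $\Lambda$, choose $r_0\le\Lambda^{-p/n}$ with $\mu r_0^{n-t}\le\Lambda^{-p}$. To each $x\in E'$ attach the ball centered at $x$ whose radius is the supremum of $r_0$ and of all $r$ with $a(B(x,r))\ge\Lambda$. These radii are $O(\Lambda^{-p/n})$, and $a(5B)\le\Lambda$ for each such ball.

Select a disjoint subfamily $\{B_j\}$, with radii $r_j$, such that the balls $5B_j$ cover $E'$. For large $\Lambda$ we have $\sum r_j^t\le\mu$. Treating the radii equal to $r_0$ and those greater than $r_0$ separately, we also have $\sum r_j^n\lesssim\Lambda^{-p}$. Since $t'=t(1-t'/p)+nt'/p$, H\"older's inequality yields
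\[
\sum_j(\diam f(5B_j))^{t'}\lesssim\Lambda^{t'}\Bigl(\sum r_j^t\Bigr)^{1-t'/p}\Bigl(\sum r_j^n\Bigr)^{t'/p}\lesssim\mu^{1-t'/p}.
\]
Letting $\Lambda\to\infty$ gives $\H^{t'}(fE')\lesssim\mu^{1-t'/p}$. Packing premeasure is finitely subadditive. So if $E$ has zero packing measure, then for each $\mu>0$ it is an increasing union of such sets $E'$. This proves (b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} E.~Acerbi and N.~Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984), 125--145.

\bibitem{Ag} A.~Agazzi, K.~Astala, R.~Ba\~nuelos, et al., \emph{Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform}, arXiv:2609.28311.

\bibitem{Ah} L.~V.~Ahlfors, \emph{A somewhat new approach to quasiconformal mappings in $\R^n$}, Lecture Notes in Math. \textbf{599}, Springer, 1977, 1--6.

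\bibitem{As} K.~Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. \textbf{173} (1994), 37--60.

\bibitem{FJM} G.~Friesecke, R.~D.~James and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

\bibitem{G1} F.~W.~Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. \textbf{130} (1973), 265--277.

\bibitem{G2} F.~W.~Gehring, \emph{Topics in quasiconformal mappings}, Proc. Internat. Congress of Mathematicians (Berkeley, 1986), 62--80.

\bibitem{GV} F.~W.~Gehring and J.~V\"ais\"al\"a, \emph{Hausdorff dimension and quasiconformal mappings}, J. London Math. Soc. (2) \textbf{6} (1973), 504--512.

\bibitem{HBL} Ti Ren Huang, Bian Yao Kai and Xin Yu Li, \emph{Sharp higher integrability and extremal distributions for mappings of bounded distortion}, arXiv:2612.42134.

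\bibitem{IM} T.~Iwaniec and G.~Martin, \emph{Quasiregular mappings in even dimensions}, Acta Math. \textbf{170} (1993), 29--81.

\bibitem{LSU} M.~T.~Lacey, E.~T.~Sawyer and I.~Uriarte-Tuero, \emph{Astala's conjecture on distortion of Hausdorff measures under quasiconformal maps in the plane}, Acta Math. \textbf{204} (2010), 273--292.

\bibitem{Re} Yu.~G.~Reshetnyak, \emph{Space Mappings with Bounded Distortion}, Amer. Math. Soc., 1989.

\end{thebibliography}

\end{document}
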